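\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[parfill]{parskip}
\usepackage[round]{natbib}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}
\newcommand{\E}{\mathbb{E}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\logit}{\operatorname{logit}}
\newcommand{\QED}{\hfill\ensuremath{\square}}

\title{Large Sample Equivalence of Matched Studies\\ and Randomized Experiments}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Matched observational studies are usually analyzed as if treatment had been
randomized within pairs. With continuous covariates the pairs are inexact, and
this analysis can fail even in large samples. Can any matching method justify
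it? We answer this question for an unknown propensity score of H\"older
smoothness $\alpha$ in $d$ dimensions, with no model for the outcomes. If
$\alpha>d/2$, matching combined with the deletion of a vanishing fraction of the
units yields a sample whose total variation distance from a paired randomized
experiment tends to zero. The number of pairs is asymptotically the largest
possible, and a version with larger matched sets attains the semiparametric
efficiency bound. If $\alpha\le d/2$, no method turns a positive fraction of the
sample into an experiment. The largest attainable experiment then has
$n^{\gamma+o(1)}$ pairs, where
$\gamma=\min\{4\alpha/(2\alpha+d),\,2(\alpha+1)/(d+2)\}$. We also find the exact
thresholds, $d^2/4$ and $d^2/2-1$ for $d\ge2$, under two stricter requirements
on the design.
\end{abstract}

Keywords: Causal Inference; Matching Methods; Minimax Theory; Observational
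Studies; Randomization Inference

\section{Introduction}

Matching aims to find a randomized experiment inside an observational study. If
treatment is ignorable and paired units have equal propensity scores, then
treatment within each pair is decided by a fair coin \citep{rr83}. The methods
of randomized experiments then apply to any outcome and any test statistic, and
hidden bias can be studied by sensitivity analysis \citep{r02}. The whole
argument depends on the pairs being exact.

With continuous covariates the pairs are not exact, and the discrepancies
matter. They can make matching estimators converge slowly \citep{ai06} or to the
wrong limit \citep{s22}, and they can invalidate randomization tests
\citep{h09,gr23}. For optimal pair matching with a quadratic distance,
\citet{j26} proves that the difference-in-means randomization test is valid when
$d\le3$, controls are abundant, and the outcome regression is twice
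differentiable. She also shows that the test can fail when $d=4$. A further
difficulty is that the pairs are chosen after looking at the treatments, so
conditioning on them changes the assignment distribution \citep{pbm21,ph24}.

Two kinds of remedy have been studied. The first concentrates on an average
effect. \citet{wz19} study the efficiency of matching for aggregate covariate
balance, and \citet{ldh23} prove efficiency for bias-corrected matching with many
neighbors. Such results place conditions on the outcome regression and do not
describe the distribution of treatment within the matched sets. The second kind
bounds that distribution in total variation. Permutation within small covariate
cells \citep{knbw22} does not benefit from smoothness beyond one derivative: for
pairs at distance $n^{-1/d}$, the bound is of order $n^{1/2-1/d}$. Permutation
with estimated probabilities \citep{bwbs20,ph24} allows any dimension, but its
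guarantee calls for an auxiliary sample much larger than the study itself, even
under a logistic model.

Here we determine when matching can reproduce a randomized experiment and how
large that experiment can be. We construct a method, \emph{matching for
randomization}, that succeeds whenever the propensity score has smoothness
$\alpha>d/2$. It needs no auxiliary sample, no smoothness of the outcomes, and no
condition on the covariate distribution beyond bounded support. We prove that no
method succeeds with substantially more pairs, or with a positive fraction of
the sample and less smoothness. Below the threshold we find the exponent of the
largest attainable experiment. To our knowledge, these are the first sharp
results on this question.

The method connects matching to rejection sampling \citep{vn51}. We form small
sets of similar units and delete each set with a small probability that offsets
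its departure from random assignment. The correct probability is unknown and
cannot be estimated accurately enough. However, a decision made with a random
probability has the same law as a decision made with its mean, which is the idea
behind Bernoulli factories \citep{ko94}. It is therefore enough to give each set
a crude estimate that is nearly unbiased and independent of all the others. We
build these estimates from two known tools: barycentric spanners \citep{ak08},
and Taylor expansions evaluated at independent estimates \citep{ink87}.

Section~\ref{sec:method} defines the problem and the method.
Section~\ref{sec:results} states and discusses the results, and
Section~\ref{sec:conclusion} describes their limits. The Supplementary Materials
contain the proofs.

\section{Matching for randomization}\label{sec:method}

Consider $n$ independent and identically distributed units. Unit $i$ has
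covariates $X_i\in[0,1]^d$, a treatment $Z_i\in\{0,1\}$, and a vector $U_i$ that
holds its potential outcomes $Y_i(0),Y_i(1)$ and any unobserved covariates. The
observed outcome is $Y_i=Y_i(Z_i)$. Write $\pi(x)=\Pr(Z_i=1\mid X_i=x)$ and
$\pi_i=\pi(X_i)$, and let $X,Z,U$ collect the values of all $n$ units. Treatment
is \emph{ignorable} if $Z_i$ and $U_i$ are independent given $X_i$.

A \emph{design} is any rule, possibly randomized, that maps $(X,Z)$ to a
collection $M$ of disjoint unordered sets, each containing both treated and
control units. In a \emph{pair design} every set has two units, and $N$ denotes
the number of pairs. Let $Z^*$ be obtained from $Z$ by an independent uniform
permutation within each set of $M$. A subscript $M$ restricts a vector to the
matched units. We measure the distance from a randomized experiment by
\begin{equation}\label{eq:Delta}
\Delta(\pi)=\TV\{(X,M,Z_M),\ (X,M,Z^*_M)\},
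\end{equation}
where $\TV$ is the total variation distance between the two laws.

Under ignorability, $U$ can be appended to both sides of \eqref{eq:Delta} without
changing its value. For a pair design, $\Delta$ is then the expected distance
between the law of $Z_M$ given $(X,U,M)$ and that of $N$ fair coins. Any test or
confidence set that uses the matched treatments and outcomes, and is valid in a
paired experiment, has its nominal error rate up to $\Delta$. Small $\Delta$ also
implies balance. For every function $g(X_i,U_i)$ bounded by one, Hoeffding's
inequality shows that the mean pair difference exceeds $2x/\sqrt N$ in absolute
value with probability at most $2e^{-x^2/2}+\Delta$.

We first describe what one could do if $\pi$ were known. Let $S$ be a set of $m$
units chosen from the covariates, with a fixed reference member $o$. Put
\[
f(z,p)=p^z(1-p)^{1-z},\qquad
L_S(z)=\prod_{i\in S}\frac{f(z_i,\pi_o)}{f(z_i,\pi_i)}.
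\]
The \emph{oracle rule} keeps $S$ with probability $(1-\varepsilon)L_S(Z_S)$,
independently across sets. This number is at most one if the units of $S$ are
similar enough. It gives
\begin{equation}\label{eq:oracle}
\Pr(S\text{ is kept},\ Z_S=z\mid X)=(1-\varepsilon)\prod_{i\in S}f(z_i,\pi_o).
\end{equation}
Thus each set is kept with probability $1-\varepsilon$, and the treatments in a
kept set are independent and identically distributed.

Our method imitates this rule. Its inputs are a smoothness $\alpha$, an overlap
bound $c_0$, and a set size $m\ge2$. Let $B(x)$ be the vector of all $q$
monomials of degree at most $\ell=\lceil\alpha\rceil-1$. A \emph{spanner} of a
nonempty collection of units is a subcollection $H$ whose vectors $B(X_j)$ are
linearly independent and satisfy
\begin{equation}\label{eq:spanner}
B(X_i)=\sum_{j\in H}w^H_{ij}B(X_j),\qquad |w^H_{ij}|\le1,
\end{equation}
for every unit $i$ in the collection. One always exists: choose among these
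vectors a basis of their span with maximal volume, and apply Cramer's rule. Note
that $|H|\le q$ and $\sum_jw^H_{ij}=1$. With the constant $C_1$ of
Lemma~\ref{lem:thin}, set
\[
\varepsilon=\frac1{m^2},\qquad \rho=\frac1{C_1m^3},\qquad
\gamma_1=\min\Big\{\frac1{16},\frac{\min(\alpha,1)}{2d}\Big\},\qquad
J=\Big\lceil\frac{\alpha+1}{d\gamma_1}\Big\rceil .
\]
In the following steps, any unspecified choice is made by a fixed rule that uses
only the covariates and the unit labels.

\begin{enumerate}
\item \emph{Pilot.} Divide $[0,1]^d$ into congruent dyadic cubes with side of
order $n^{-1/(2d)}$. In each cube reserve $2\lceil n^{1/4}\rceil$ units, or all
units if there are fewer. In the first case, arrange them in twos and choose one
of each two by a fair coin. Let $p$ be the treated fraction among the chosen
units, truncated to $[c_0,1-c_0]$.

\item \emph{Spanners.} Refine the grid to the finest dyadic grid with at most
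$n/m^{3q+2}$ cubes, and call its side $b$. In a fine cube with $n'$ unreserved
units, repeatedly reserve a spanner of the remaining units. Stop after
$2J\lfloor n'/m\rfloor$ spanners or when no unit remains.

\item \emph{Matching.} Take a spanner $H_0$ of the units that remain in the cube,
without reserving it, and put $u_i=(w^{H_0}_{ik})_{k\in H_0}$. Cut each axis of
$[-1,1]^{|H_0|}$ into $\lceil2/\rho\rceil$ equal intervals. Divide the units
whose $u_i$ lie in the same box into sets of size $m$, and reserve the fewer than
$m$ left over. Give each set $2J$ spanners of its own from Step~2, arranged in
twos, and choose one of each two by a fair coin.

\item \emph{Deletion.} For a set $S$ with chosen spanners $H_1,\dots,H_J$, put
$e=(1,\dots,1)^\top$ and
\begin{gather}
\hat\theta_j=\Big(\sum_{l\in H_j}w^{H_j}_{kl}Z_l\Big)_{k\in H_0},\qquad
F_z(\vartheta)=\prod_{i\in S}
\frac{f(z_i,u_o^\top\vartheta)}{f(z_i,u_i^\top\vartheta)},\nonumber\\
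\hat L_S(z)=1+\sum_{j=1}^J\frac1{j!}\,
D^jF_z(pe)\,[\hat\theta_1-pe,\dots,\hat\theta_j-pe],\label{eq:Lhat}
\end{gather}
where $D^jF_z$ is the $j$th derivative, viewed as a $j$-linear form. Keep $S$
with probability $(1-\varepsilon)\hat L_S(Z_S)$, independently across sets.

\item \emph{Pairing.} In each kept set, choose uniformly at random among the
largest pairings of treated units with controls.
\end{enumerate}

\section{Asymptotic properties of matching for randomization}\label{sec:results}

We use two assumptions. The first is in force throughout.

\begin{assumption}\label{a:prop}
The propensity score belongs to the class $\Pi$ of functions on $[0,1]^d$ that
satisfy the following conditions, for fixed $\alpha>0$, $c_0\in(0,1/2)$, and
$C_0>0$.
\begin{enumerate}
\item $c_0\le\pi(x)\le1-c_0$.
\item The partial derivatives of $\pi-1/2$ of order at most $\ell$ are bounded by
$C_0$. Those of order $\ell$ are H\"older continuous with exponent $\alpha-\ell$
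and constant $C_0$.
\end{enumerate}
\end{assumption}

\begin{assumption}\label{a:dens}
The covariates have a fixed density on $[0,1]^d$ that is bounded above and away
from zero.
\end{assumption}

Assumption~\ref{a:prop} consists of the usual overlap and smoothness conditions.
The method of Section~\ref{sec:method} does not need Assumption~\ref{a:dens}.
Our lower bounds use it, and they hold even if the density is known. Below, $c$
and $C$ are positive constants that may change from line to line. They do not
depend on $n$, $m$, or $\pi\in\Pi$.

\begin{thm}\label{thm:main}
\begin{enumerate}
\item[(a)] Let $\alpha>d/2$, $n\ge C$, and $2\le m\le(\log n)^3$. For every
covariate distribution and every $\pi\in\Pi$, matching for randomization satisfies
\[
\Delta(\pi)\le Cm^Cn^{1/2-\alpha/d},\qquad
\E\Big\{\sum_{i=1}^n\min(\pi_i,1-\pi_i)-N\Big\}_+\le\frac{Cn}{\sqrt m}.
\]
The constant does not depend on the covariate distribution.
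\item[(b)] Every pair design satisfies
$\E N\le n\,\E\min(\pi_i,1-\pi_i)+n\Delta(\pi)$.
\item[(c)] Let Assumption~\ref{a:dens} hold and let $\kappa>0$. For any $\alpha>0$
and all large $n$, every pair design with $\inf_{\Pi}\E N\ge\kappa n$ satisfies
\[
\sup_{\pi\in\Pi}\Delta(\pi)\ge c\min(1,n^{1/2-\alpha/d}).
\]
\end{enumerate}
\end{thm}

\textbf{Proof sketch.}
Spanners reproduce polynomials, so $\hat\theta_j$ has bias $O(b^\alpha)$ even
though its variance does not vanish. The $\hat\theta_j$ are independent, so
$\hat L_S$ is nearly unbiased for $L_S$. Step~3 makes the derivatives of $F_z$
small, which keeps $\hat L_S$ close to one. Different sets use different
spanners, so their squared biases add. This gives a distance of order
$\sqrt n\,b^\alpha$, up to a power of $m$. For (c) we perturb $\pi$ by bumps so
narrow that most contain at most one unit, a type of prior used by
\citet{rtlv09}. Section~\ref{app:main} gives the details. \QED

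Taking $m=\lceil\log n\rceil$ gives $\Delta\to0$ with
$n\,\E\min(\pi_i,1-\pi_i)-o_p(n)$ pairs. If $\pi\le1/2$, almost all treated units
are matched. Cardinality matching \citep{zpr14} seeks the largest paired sample
that balances a chosen list of functions. Theorem~\ref{thm:main} solves the
corresponding asymptotic problem when the pairs must behave like an experiment
in every respect. For fixed large $m$, parts (a) and (c) give the optimal order
of $\Delta$. The lower bounds also cover designs with larger sets, because
applying Step~5 to such a design at most doubles $\Delta$.

When $\alpha\le d/2$, a smaller experiment can still be recovered. Define
\[
\gamma=\begin{cases}
4\alpha/(2\alpha+d),&\alpha\le1,\\
2(\alpha+1)/(d+2),&\alpha>1.
\end{cases}
\]

\begin{thm}\label{thm:size}
Let Assumption~\ref{a:dens} hold and let $\alpha\le d/2$.
\begin{enumerate}
\item[(a)] For every sequence $N_n=o(n^\gamma)$, there are pair designs with
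$\inf_\Pi\Pr(N\ge N_n)\to1$ and $\sup_\Pi\Delta\to0$.
\item[(b)] If $\gamma'>\gamma$ and a sequence of pair designs has
$\inf_\Pi\Pr(N\ge n^{\gamma'})\to1$, then $\sup_\Pi\Delta\to1$.
\end{enumerate}
\end{thm}

The design in (a) selects unusually close pairs and corrects them with units
from a larger neighborhood. This use of two scales has a counterpart in variance
estimation \citep{dmrw26,al26} and in the estimation of conditional effects
\citep{hl26}. Part (b) concerns the distance \eqref{eq:Delta}, which conditions
on the covariates of all $n$ units.

We next turn to hidden bias and to estimation of the average treatment effect
$\mu=\E\{Y_i(1)-Y_i(0)\}$. Pairs discard the surplus units of the locally more
common treatment, so to estimate $\mu$ we use the kept sets themselves. We must
also represent the reserved units.

Let $m=\lceil(\log n)^2\rceil$ and $I_1=\{1,\dots,n\}$. In round $k$, apply
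Steps~1--4 to the units in $I_k$, with $|I_k|$ in place of $n$. A reserved unit
that took part in a coin toss enters $I_{k+1}$ if it was not chosen. Every other
reserved unit enters $I_{k+1}$ on a fair coin of its own. Stop after the first
round $K$ with $|I_{K+1}|\le n^{1/4}$. Let $M_k$ be the sets kept in round $k$
that contain both treatments, and let $\bar Y_{Sz}$ be the mean outcome in $S$
under treatment $z$. The estimator is
\begin{equation}\label{eq:muhat}
\hat\mu=\frac{m}{n(1-\varepsilon)}\sum_{k=1}^K2^{k-1}
\sum_{S\in M_k}(\bar Y_{S1}-\bar Y_{S0}).
\end{equation}

\begin{thm}\label{thm:inf}
Let $\alpha>d/2$ and let the covariate distribution be arbitrary.
\begin{enumerate}
\item[(a)] Do not assume ignorability. Suppose
$\tilde\pi_i=\Pr(Z_i=1\mid X_i,U_i)\in(0,1)$, and put
$\lambda_i=\tilde\pi_i(1-\pi_i)/\{\pi_i(1-\tilde\pi_i)\}$. In the design of
Theorem~\ref{thm:main}(a), let $Z^\dagger$ treat unit $i$ of the pair $\{i,j\}$
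with probability $\lambda_i/(\lambda_i+\lambda_j)$, and unit $j$ otherwise,
independently across pairs. Then
\[
\TV\{(X,M,U_M,Z_M),\ (X,M,U_M,Z^\dagger_M)\}\le Cm^Cn^{1/2-\alpha/d}.
\]
\item[(b)] The design $M=M_1\cup\dots\cup M_K$ has $\sup_\Pi\Delta\to0$ and
contains $n-o_p(n)$ units. For any fixed distribution with ignorable treatment
and $\sup_{x,z}\E\{Y_i(z)^4\mid X_i=x\}<\infty$, we have
$\sqrt n(\hat\mu-\mu)\stackrel{d}{\to}\mathcal N(0,V_{opt})$. Here
\[
V_{opt}=\E\Big[\frac{\Var\{Y_i(1)\mid X_i\}}{\pi_i}
+\frac{\Var\{Y_i(0)\mid X_i\}}{1-\pi_i}+\{\tau(X_i)-\mu\}^2\Big]
\]
and $\tau(x)=\E\{Y_i(1)-Y_i(0)\mid X_i=x\}$.
\end{enumerate}
\end{thm}

Suppose $\Gamma^{-1/2}\le\lambda_i\le\Gamma^{1/2}$, as in the model of
\citet{t06}. Then the odds within each pair under $Z^\dagger$ lie in
$[1/\Gamma,\Gamma]$. By (a), the sensitivity analysis of \citet{r02} at $\Gamma$
is asymptotically valid, although the pairs are inexact.

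The variance in (b) is the efficiency bound of \citet{h98}. Higher order
influence functions attain this bound under comparable or weaker smoothness of
$\pi$, when the outcome regression is also smooth \citep{lmnr17}. What (b) adds
is that a single matched sample supports both efficient estimation and
randomization inference, with outcome regressions that need only be measurable.

Finally, we examine two features of the method. Its guarantee averages over the
treatments of the unmatched units, and its deletion step looks at which units
within a set are treated. To rule out the first feature, replace $\Delta$ by
\[
\Delta^+(\pi)=\TV\{(X,M,Z),\ (X,M,Z^*)\}\ge\Delta(\pi).
\]
To rule out the second, call a pair design \emph{swap invariant} if
$\Pr(M\mid X,Z)$ is unchanged when the two treatments in any pair of $M$ are
exchanged. For such designs the selection of the pairs can be ignored in the
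conditional analysis, and $\Delta^+=\Delta$. Each restriction has an exact cost.

\begin{thm}\label{thm:strict}
Let Assumption~\ref{a:dens} hold and let $d\ge2$.
\begin{enumerate}
\item[(a)] If $\alpha>d^2/4$, there are pair designs with
$\E N\ge n\,\E\min(\pi_i,1-\pi_i)-o(n)$ and $\Delta^+\to0$, uniformly over $\Pi$.
If $\alpha\le d^2/4$, every sequence of pair designs with
$\inf_\Pi\E N\ge\kappa n$, for some $\kappa>0$, has
$\liminf_n\sup_\Pi\Delta^+>0$.
\item[(b)] Among swap invariant designs, both statements hold with $d^2/2-1$ in
place of $d^2/4$.
\end{enumerate}
\end{thm}

With four covariates, for example, the three thresholds $d/2$, $d^2/4$, and
$d^2/2-1$ are 2, 4, and 7. The design that attains (b) matches on the covariates
and on an estimated propensity score together, much as \citet{rr85} recommended.
Closeness in the covariates makes the estimation error nearly equal for the two
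units, so that closeness in the estimated score carries over to the true score.
\citet{h23} uses a related principle to choose calipers. Part (b) gives the
smoothness at which this practice can reproduce an experiment, and shows that no
swap invariant design needs less.

\section{Concluding Remarks}\label{sec:conclusion}

We have shown that matching can turn a positive fraction of an observational
study into a randomized experiment exactly when the propensity score has
smoothness greater than $d/2$. In that range there is no first-order cost in the
number of pairs or, with larger sets, in efficiency. Outside it, the attainable
experiment has $n^{\gamma+o(1)}$ pairs.

These results describe what is possible in large samples. The constants in our
construction grow rapidly with the dimension, and we make no claim about its
performance at ordinary sample sizes. A practical version, perhaps combined with
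integer programming, remains to be developed. It is also open whether the factor
$n^{o(1)}$ in Theorem~\ref{thm:size} can be removed, and what replaces the
condition $\alpha>d/2$ when the number of covariates grows with $n$.

\clearpage
\appendix
{\Large\textbf{Supplementary Materials}}

We use three standard facts. First, the Paley--Zygmund inequality gives
\begin{equation}\tag{PZ}\label{eq:PZ}
\E W^4\le C(\E W^2)^2\quad\Longrightarrow\quad
\Pr\{W^2\ge\E W^2/2\}\ge1/(4C).
\end{equation}
Second, on a cube of side $b$, a function $\pi\in\Pi$ differs from its Taylor
polynomial of degree $\ell$ at a corner by at most $Cb^\alpha$. If $\alpha>1$,
the gradient of this difference is at most $Cb^{\alpha-1}$. Third, if the law of
$(X,M,Z_M)$ is within $x$ of a law that is invariant under permutations within
the matched sets, then $\Delta\le2x$.

\section{Proof of Theorem \ref{thm:main}}\label{app:main}

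We begin with a lemma that compares the deletion rule with the oracle rule. The
covariates are held fixed in it.

\begin{lemma}\label{lem:thin}
Consider $G$ disjoint sets of $m$ units, and let $0<\varepsilon\le1/4$. Suppose
each set $S$ has the following objects, where all vectors have a common dimension
at most $q$.
\begin{enumerate}
\item[(i)] Vectors $e$ and $u_i$, $i\in S$, with entries in $[-1,1]$, such that
$u_i^\top e=1$ and $\|u_i-u_o\|_\infty\le\rho$.
\item[(ii)] A vector $\theta$ whose residuals $r_i=\pi_i-u_i^\top\theta$ satisfy
$|r_i|\le\delta$ and $|r_i-r_o|\le\delta'$.
\item[(iii)] A number $p\in[c_0,1-c_0]$ with $\|\theta-pe\|_\infty\le\xi$.
\item[(iv)] Random vectors $\hat\theta_1,\dots,\hat\theta_J$ with
$\|\hat\theta_j\|_\infty\le A$ and $\|\E\hat\theta_j-\theta\|_\infty\le\delta$.
\end{enumerate}
Suppose the $GJ$ random vectors are mutually independent, and independent of the
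variables $(U_i,Z_i)$ of the units in the sets. There is a constant
$C_1=C_1(q,J,A,c_0)$ with the following property. If
\[
C_1m\rho\le\varepsilon\qquad\text{and}\qquad
\zeta:=C_1m(\delta'+\rho\delta+\xi^{J+1})\le\varepsilon,
\]
then $|\hat L_S-1|\le\varepsilon/2$, and both rules use probabilities in $[0,1]$.
Given any values of those $(U_i,Z_i)$, the laws of the $G$ decisions under the
two rules differ by at most $\zeta\sqrt{G/\varepsilon}$ in total variation.
\end{lemma}

\paragraph{Proof.}
Let $\vartheta$ be complex with $\|\vartheta-pe\|_\infty\le c_0/(2q)$. Then
$|u_i^\top\vartheta-p|\le c_0/2$, so each denominator of $F_z$ has modulus at
least $c_0/2$. It differs from its numerator by
$|(u_o-u_i)^\top(\vartheta-pe)|\le\rho c_0/2$. Each factor of $F_z$ is therefore
within $\rho$ of one. Hence $F_z$ is holomorphic on this polydisc, $F_z(pe)=1$,
and $|F_z-1|\le2m\rho$. By Cauchy's estimates, all partial derivatives of orders
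$1,\dots,J+1$ are at most $Cm\rho$ on the polydisc of half the radius. For large
$C_1$ this smaller polydisc contains $\theta$, and
$|\hat L_S-1|\le Cm\rho\le\varepsilon/2$.

By independence and multilinearity, $\E\hat L_S(z)$ is \eqref{eq:Lhat} with each
$\hat\theta_j$ replaced by its mean. Replacing these means by $\theta$ changes
the value by at most $Cm\rho\delta$ and gives the Taylor polynomial of $F_z$.
Thus
\[
|\E\hat L_S(z)-F_z(\theta)|\le Cm(\rho\delta+\xi^{J+1}).
\]
Next write $P_i=u_i^\top\theta$. For a factor with $z_i=1$,
\[
\frac{\pi_o}{\pi_i}-\frac{P_o}{P_i}
=\frac{r_o-r_i}{\pi_i}+(P_o-P_i)\Big(\frac1{\pi_i}-\frac1{P_i}\Big),
\]
which is at most $C(\delta'+\rho\delta)$ in absolute value. The case $z_i=0$ is
the same, with $1-\pi$ and $1-P$. All factors of both products are $1+O(1/m)$, so
$|F_z(\theta)-L_S(z)|\le Cm(\delta'+\rho\delta)$. For large $C_1$ we obtain
$|\E\hat L_S(z)-L_S(z)|\le\zeta/2$ for every $z$. In particular,
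$L_S\le1+\varepsilon$, and the oracle rule is well defined.

Given the $(U_i,Z_i)$ in the sets, the actual decisions are independent Bernoulli
variables with means $a_S=(1-\varepsilon)\E\hat L_S(z)$, evaluated at $z=Z_S$.
These means lie in $[1/2,1-\varepsilon/2]$ and are within $\zeta/2$ of the oracle
means. The Kullback--Leibler divergence of one oracle decision from the actual
one is at most the chi-squared divergence, which is at most
$(\zeta/2)^2/\{a_S(1-a_S)\}\le\zeta^2/\varepsilon$. Summing over sets and
applying Pinsker's inequality completes the proof. \QED

In Section~\ref{sec:method}, $C_1$ is the constant of this lemma with $A=q$.

\begin{lemma}\label{lem:design}
Let $n\ge C$ and $2\le m\le(\log n)^3$. For every value of $X$, Steps~1--3
reserve at most $Cn/m$ units. Given $X$ and the coins of Steps~1 and~3, consider
the joint law of the deletion decisions and the $(U_i,Z_i)$ in the sets. This law
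is within $Cm^Cn^{1/2-\alpha/d}$ of the corresponding law under the oracle rule.
\end{lemma}

\paragraph{Proof.}
Step~1 reserves $O(n^{3/4})$ units, and Step~2 reserves at most $2Jqn/m$. Step~3
reserves at most $m\lceil2/\rho\rceil^q\le Cm^{3q+1}$ units in each of at most
$n/m^{3q+2}$ cubes. This proves the first claim.

The propensity score varies by at most $Cn^{-\gamma_1}$ on a coarse cube. By
Hoeffding's inequality, except with probability $C\sqrt n\exp(-2n^{1/8})$, every
pilot value $p$ is within $Cn^{-\gamma_1}$ of $\pi$ throughout its cube.
Condition on pilot treatments for which this holds.

Take $\theta=(\pi_k)_{k\in H_0}$. Applying \eqref{eq:spanner} to the Taylor
polynomial of $\pi$ gives $|\pi_i-\sum_{j\in H}w^H_{ij}\pi_j|\le Cb^\alpha$
whenever $H$ is a spanner of a collection that contains $i$. For $H=H_0$, this is
condition (ii) with $\delta=\delta'=Cb^\alpha$. Each spanner from Step~2 spans a
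collection that contains $H_0$, so the same bound gives (iv). Conditions (i) and
(iii) hold with $\xi=Cn^{-\gamma_1}$. The independence condition holds because
the pilot units, the reserved spanners, and the sets are disjoint.

Now $b$ is of order $(m^{3q+2}/n)^{1/d}$, and $\xi^{J+1}\le Cb^\alpha$. Thus
$\zeta\le Cmb^\alpha\le\varepsilon$ for large $n$. Lemma~\ref{lem:thin} gives
the bound $Cm^2b^\alpha\sqrt n$. The probability of a bad pilot is of smaller
order. The inequality $|\hat L_S-1|\le\varepsilon/2$ does not use the accuracy of
the pilot, so Step~4 is well defined on that event as well. \QED

\paragraph{Proof of part (a).}
Under the oracle rule, \eqref{eq:oracle} shows that the probability of a
treatment vector in a kept set depends only on its number of treated units. The
same is true of the probability of each admissible pairing in Step~5. The oracle
law of $(X,M,Z_M)$ is therefore invariant under swaps within pairs.
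Lemma~\ref{lem:design} gives the bound on $\Delta$.

Let $T_S$ be the number of treated units in a set $S$. Then
\begin{equation}\label{eq:count}
\min(T_S,|S|-T_S)\ge\sum_{i\in S}\min(\pi_i,1-\pi_i)
-\Big|T_S-\sum_{i\in S}\pi_i\Big|.
\end{equation}
The last terms have total expectation at most $n/\sqrt m$. At most $Cn/m$ units
are reserved. Each set is deleted with probability at most $2\varepsilon$, which
costs at most $2n/m^2$ units on average. This gives the bound on $N$.

\paragraph{Proof of part (b).}
Among matched units with $\pi_i\ge1/2$, let $W$ be the number of treated units
minus the number of controls. Counting pairs by their treated members gives
\[
N\le\#\{i:Z_i=1,\ \pi_i<1/2\}+\#\{i:Z_i=0,\ \pi_i\ge1/2\}+W.
\]
The first two terms have total mean $n\,\E\min(\pi_i,1-\pi_i)$. We have
$|W|\le n/2$, and $W$ has mean zero when computed from $Z^*$. Hence
$\E W\le n\Delta$.

\paragraph{Proof of part (c).}
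Fix a small $s>0$. Divide $[0,1]^d$ into cubes of side
$h=1/\lceil(n/s)^{1/d}\rceil$. Let $0\le\psi\le1$ be smooth, compactly supported
in $(0,1)^d$, and equal to one on a set of volume at least $1-s$, which we call
the core. Let $\psi_k$ be its rescaling to cube $k$. For independent fair signs
$\omega_k$, put
\[
\pi_\omega=\frac12+\delta\sum_k\omega_k\psi_k,\qquad\delta=ch^\alpha.
\]
For small $c$, all these functions belong to $\Pi$ and $\delta\le1/4$.
Probabilities below include the draw of $\omega$.

Call a unit isolated if it lies in the core of its cube and is alone in that
cube. The expected number of other units is at most $Csn\le\kappa n/2$ for small
$s$. Let $N'$ count the matched pairs with two isolated units. Then
$\E N'\ge\kappa n/2$. Since $N'\le n/2$, we have
$\Pr(N'\ge\kappa n/4)\ge\kappa/2$.

Let $k(i)$ be the cube of unit $i$, and let $T=\sum_i(2Z_i-1)\omega_{k(i)}$,
summed over the units of these $N'$ pairs. The design is independent of $\omega$
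given $(X,Z)$. By Bayes' rule, given $(X,Z,M)$ the $2N'$ summands are independent
signs, each positive with probability $1/2+\delta$. The conditional probabilities
of $T=x$ and $T=-x$ have ratio $\{(1+2\delta)/(1-2\delta)\}^x\ge e^{4\delta x}$
for $x>0$. Together with \eqref{eq:PZ}, this gives
\[
\E\{\operatorname{sign}(T)\mid X,Z,M\}\ge\E\{\tanh(2\delta|T|)\mid X,Z,M\}
\ge c\min(1,\delta\sqrt{N'}).
\]
For fixed $\omega$, $T$ is a function of $(X,M,Z_M)$, and its law is symmetric
when it is computed from $Z^*$. Therefore
$2\sup_\Pi\Delta\ge\E\operatorname{sign}(T)\ge c\min(1,n^{1/2-\alpha/d})$. \QED

\section{Proof of Theorem \ref{thm:size}}\label{app:size}

Write $\bar\alpha=\min(\alpha,1)$, so that
\begin{equation}\label{eq:gamma}
\gamma(d+2\bar\alpha)=2(\alpha+\bar\alpha).
\end{equation}

We first describe a replacement for spanners under Assumption~\ref{a:dens}. Fix
$q$ points of $(0,1)^d$ at which polynomials of degree at most $\ell$ interpolate
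uniquely. Surround them by disjoint balls, small enough that the interpolation
matrix has a uniformly bounded inverse for any choice of one point per ball.
Rescale these balls to a cube of side $b$. An \emph{interpolation group} consists
of one unit from each rescaled ball.

Let $\theta$ be the coefficient vector of the Taylor polynomial of $\pi$ at the
lower corner of the cube, in local coordinates on $[0,1]^d$. Interpolating the
treatments of a group gives a coefficient vector $\hat\theta$ with
\begin{equation}\label{eq:interp}
\|\hat\theta\|_\infty\le C,\qquad
\|\E(\hat\theta\mid X)-\theta\|_\infty\le Cb^\alpha.
\end{equation}

\paragraph{Proof of part (a).}
Let $t=s_nn^{(\gamma-1)/d}$, where $s_n\to0$ so slowly that
$nt^d/(N_n+1)\to\infty$. Use the second half of the sample to compute pilot
values as in Step~1. With probability tending to one, every coarse cube has
enough units and its pilot value is accurate to $Cn^{-\gamma_1}$.

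Draw a Poisson number with mean $n/4$, and take that many units from the first
half. This is possible with probability tending to one, so we may treat their
covariates as a Poisson process. Use a dyadic grid with side $b$ of order
$n^{-1/d}$. Call a cube usable if it contains $J$ disjoint interpolation groups
and two further units within distance $tb$ of each other.

The cubes are usable independently, each with probability at least $ct^d$.
Indeed, each interpolation ball contains at least $J$ units with probability at
least $c$. A further fixed ball, disjoint from these, contains exactly two units
with probability at least $c$. Those two are within $tb$ with conditional
probability at least $ct^d$. Thus, with probability tending to one, we can select
$G=\lfloor cnt^d\rfloor$ usable cubes.

Apply Lemma~\ref{lem:thin} to the close couples in these cubes, with $m=2$ and
$\varepsilon=1/4$. Take $u_i$ to be the monomials in the local coordinates of
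$X_i$, and take $e$ to be the coefficient vector of the constant one. Take
$\hat\theta_j$ from \eqref{eq:interp}. The conditions hold with
\[
\rho=Ct,\qquad\delta=Cb^\alpha,\qquad\delta'=Cb^\alpha t^{\bar\alpha},\qquad
\xi=Cn^{-\gamma_1}.
\]
The value of $\delta'$ follows from H\"older continuity if $\alpha\le1$, and from
the gradient bound on the Taylor remainder otherwise. The value of $\xi$ uses the
fact that the nonconstant coefficients of $\theta$ are $O(b)$.

Since $t\ge n^{-1/d}$ for large $n$, the choice of $J$ gives
$\zeta\le Cb^\alpha t^{\bar\alpha}$. By \eqref{eq:gamma}, the squared distance
from the oracle law is at most
\[
Cnt^{d+2\bar\alpha}b^{2\alpha}\le Cs_n^{d+2\bar\alpha}\to0.
\]
Return the kept couples that have different treatments. The oracle law is
invariant under swaps. Under that law, the $G$ couples are returned
independently, each with probability at least $(3/2)c_0(1-c_0)$. Both claims
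follow.

\paragraph{Proof of part (b).}
We may assume $\gamma'<1$. We construct a prior under which the propensity score
of almost every unit can be varied while those of all other units stay fixed.
Choose a scale $h$, a level $t$, and a degree $D$ as follows:
\[
\begin{array}{llll}
\alpha\le1:& h=n^{(\gamma-2)/d},& t=1,& D=0;\\[2pt]
\alpha>1:& h=n^{-(1+s)/d},& t=n^{(\gamma-1)/d},& D=\lceil1/s\rceil.
\end{array}
\]
Here $s>0$ is a small constant. By \eqref{eq:gamma}, in both cases
\begin{equation}\label{eq:signal}
n^{\gamma'}h^{2\alpha}t^2\ge n^c.
\end{equation}

Let $x_k$ range over the points of $h\mathbb Z^d$ within sup-norm distance $h$ of
$[0,1]^d$. Let $\psi$ be smooth, supported in $[-1,1]^d$, and equal to one on
$[-1/2,1/2]^d$. Put
\[
g_\omega(x)=\sum_k\sum_{|\nu|\le D}\omega_{k\nu}
\Big(\frac{x-x_k}h\Big)^{\nu}\psi\Big(\frac{x-x_k}h\Big),\qquad
\logit\pi_\omega=\delta g_\omega,\qquad\delta=\frac{h^\alpha}{(\log n)^2},
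\]
with independent standard Normal coefficients. The event
$\mathcal E=\{\|\omega\|_\infty\le\log n\}$ has probability tending to one. On
it, the H\"older norm of $\delta g_\omega$ is $O(1/\log n)$, so
$\pi_\omega\in\Pi$ for large $n$.

Let $x_{k(i)}$ be the grid point nearest to $X_i$. The neighbors of $i$ are the
other units $j$ with $\|X_j-x_{k(i)}\|_\infty\le h$. Call $i$ good if it has at
most $D$ neighbors and
\[
Q_i:=\prod_{\text{neighbors }j}\frac{\|X_i-X_j\|}{h}\ge t.
\]
The expected number of units that are not good is $o(n^{\gamma'})$. For
$\alpha\le1$, it is at most $Cn^2h^d=Cn^\gamma$. For $\alpha>1$, conditioning on
$X_i$ gives $\E Q_i^{-(d-s)}\le(1+Ch^d)^n\le C$. A union bound and Markov's
inequality then bound the expected number by $Cn(nh^d)^{D+1}+Cnt^{d-s}$. This is
$o(n^{\gamma'})$ for small $s$.

For a good unit $i$, write $y_j=(X_j-x_{k(i)})/h$ and consider the polynomial
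\[
y\longmapsto\frac t{Q_i}\prod_{\text{neighbors }j}
\frac{(y-y_j)^\top(y_i-y_j)}{\|y_i-y_j\|}.
\]
It has degree at most $D$ and bounded coefficients. Let $v_i$ have these
coefficients at grid point $k(i)$ and zeros elsewhere. Then $g_{v_i}(X_i)=t$, and
$g_{v_i}(X_j)=0$ for every $j\ne i$. Define
\[
V=\sum_{i\text{ good and matched}}(2Z_i-1)v_i,\qquad T=V^\top\omega.
\]
At most $D+1$ good units share a grid point, so $\|V\|^2\le CN$.

Given $(X,Z,M)$, the vector $V$ is fixed. The conditional density of $\omega$ is
proportional to $\exp\{-\|\omega\|^2/2+\Lambda(\omega)\}$, where $\Lambda$ is the
log likelihood of $Z$. The derivatives of $\Lambda$ in the direction $V$ satisfy
\[
\partial_V\Lambda=\delta t\sum_{i\text{ good and matched}}|Z_i-\pi_\omega(X_i)|,
\qquad 0\le-\partial_V^2\Lambda\le\delta^2t^2N.
\]
Integration by parts gives
\[
\E\{(T-\partial_V\Lambda)^2\mid X,Z,M\}
=\|V\|^2-\E(\partial_V^2\Lambda\mid X,Z,M)\le CN.
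\]
With probability tending to one, $\mathcal E$ holds, $N\ge n^{\gamma'}$, and at
least $N$ of the $2N$ matched units are good. By Chebyshev's inequality and
\eqref{eq:signal}, with probability tending to one,
\[
T\ge c_0\delta tN-\sqrt N\log n>\sqrt N(\log n)^2.
\]

For fixed $\omega\in\mathcal E$, $T$ is a function of $(X,M,Z_M)$. When computed
from $Z^*$, it is conditionally a sum of $N$ independent symmetric terms, each
bounded by $C\log n$. It then exceeds $\sqrt N(\log n)^2$ with probability at
most $C/(\log n)^2$. Hence the average of $\Delta(\pi_\omega)$ over
$\omega\in\mathcal E$ tends to one. \QED

\section{Proof of Theorem \ref{thm:inf}}

\paragraph{Proof of part (a).}
Lemma~\ref{lem:design} does not use ignorability, because it averages over the
$U_i$ of the reserved units. Under the oracle rule,
\[
\Pr(S\text{ is kept},\ Z_S=z\mid X,U_S)
=(1-\varepsilon)\prod_{i\in S}\frac{1-\tilde\pi_i}{1-\pi_i}\;
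\prod_{i\in S}f(z_i,\pi_o)\;\prod_{i\in S}\lambda_i^{z_i}.
\]
Only the last product changes under a swap within a pair, and the probability of
the pairing does not change. Under the oracle rule, the law of $Z_M$ given
$(X,M,U_M)$ is therefore that of $Z_M^\dagger$. The claim follows from
Lemma~\ref{lem:design} and the triangle inequality.

\paragraph{Proof of part (b).}
Let $R_k$ be the units reserved in round $k$, and let $A_k=I_k\setminus R_k$. By
Lemma~\ref{lem:design}, $|I_{k+1}|\le|R_k|\le n(C/m)^k$. Hence
$K=O(\log n/\log\log n)$ and $2^K\le n^{o(1)}$.

The covariates and the coins determine all the $I_k$. Round $k$ reads only
treatments in $I_k\setminus I_{k+1}$, so the rounds are conditionally
independent. Each has more than $n^{1/4}$ units, so Lemma~\ref{lem:design}
applies to each. The total distance from the oracle law is at most
$C(\log n)m^Cn^{(1/2-\alpha/d)/4}\to0$. This proves that $\Delta\to0$, and we may
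work under the oracle law from now on. Write
$\tau(A)=\sum_{i\in A}\tau(X_i)$, and note that $\tau$ is bounded.

\emph{The reserved units.} We have the identity
\[
\sum_{k=1}^K2^{k-1}\tau(A_k)=\tau(I_1)
+\sum_{k=1}^K2^{k-1}\{2\tau(I_{k+1})-\tau(R_k)\}-2^K\tau(I_{K+1}).
\]
Each unit of $R_k$ enters $I_{k+1}$ with probability $1/2$, and each coin affects
at most $2q$ units. The middle sum is thus a martingale stopped at $K$, with
variance at most $Cn\sum_{k\ge1}(4C/m)^k=o(n)$. The last term is at most
$n^{1/4+o(1)}$ in absolute value.

\emph{The deleted sets.} By \eqref{eq:oracle}, sets are kept independently with
probability $1-\varepsilon$. Replace each $\tau(A_k)$ on the left by
$(1-\varepsilon)^{-1}\sum_{S\text{ kept in round }k}\tau(S)$. This adds a
centered error with variance at most
$C\varepsilon mn\sum_{k\ge0}(4C/m)^k=o(n)$.

\emph{The errors within sets.} Let $\hat p_S$ be the treated fraction in $S$. By
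Hoeffding's inequality, $|\hat p_S-\pi_o|\le m^{-1/4}$ in all kept sets, except
with probability $2n\exp(-2\sqrt m)\le2/n$. On this event every kept set contains
both treatments, so $M_1$ contains $n-o_p(n)$ units. The two preceding steps give
\[
n\hat\mu=\sum_{i=1}^n\tau(X_i)
+\frac1{1-\varepsilon}\sum_{k=1}^K2^{k-1}\sum_{S\in M_k}W_S+o_p(\sqrt n),
\]
where $W_S=m(\bar Y_{S1}-\bar Y_{S0})-\tau(S)$. Condition on the covariates, the
coins, the kept sets, and their treated counts. The treated units in each set
then form a simple random sample. By ignorability, the $W_S$ are independent and
centered, with variances $O(m)$. Rounds $k\ge2$ therefore contribute variance
$o(n)$.

In round one, split each outcome into $Y_z(X_i)=\E\{Y_i(z)\mid X_i\}$ and a
residual. The part of $\sum_SW_S$ due to the regression functions has conditional
mean zero and variance at most
\[
C\sum_{z=0}^1\sum_{S\in M_1}\min_{y\in\mathbb R}\sum_{i\in S}\{Y_z(X_i)-y\}^2.
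\]
The diameters of the sets tend to zero uniformly. For any continuous $g$, the
term for $z$ is thus at most $C\sum_{i=1}^n\{Y_z(X_i)-g(X_i)\}^2+o(n)$.
Continuous functions are dense in $L_2$ of the covariate distribution, so this
variance is $o_p(n)$. We conclude that
\begin{multline*}
\sqrt n(\hat\mu-\mu)=\frac1{\sqrt n}\sum_{i=1}^n\{\tau(X_i)-\mu\}\\
+\frac1{(1-\varepsilon)\sqrt n}\sum_{S\in M_1}\sum_{i\in S}
\Big[\frac{Z_i\{Y_i-Y_1(X_i)\}}{\hat p_S}
-\frac{(1-Z_i)\{Y_i-Y_0(X_i)\}}{1-\hat p_S}\Big]+o_p(1).
\end{multline*}

Given $(X,Z,M)$, the summands in the second line are independent and centered,
with bounded fourth moments. We have $\max_{S\in M_1}\max_{i\in S}
|\hat p_S-\pi_i|=o_p(1)$. By \eqref{eq:oracle} and the law of large numbers, the
conditional variance of that term converges in probability to the sum of the
first two terms of $V_{opt}$. By Lyapunov's theorem, its conditional
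characteristic function converges in probability to that of a centered Normal law
with this variance. The first term is a function of $X$ and obeys the ordinary
central limit theorem. Multiplying the characteristic functions proves the
result. \QED

\section{Proof of Theorem \ref{thm:strict}}

Both thresholds are at least one. If $\alpha\le1$, then $\alpha\le d/2$, and the
negative statements follow from Theorem~\ref{thm:main}(c). We therefore assume
$\alpha>1$ and write $\eta=\logit\pi$.

Let $b$ be dyadic and of order $n^{-1/(2\alpha+d)}$. Both directions use a slope
$g$ and a radius $r$. In the lower bounds, $g$ is of order $b^{\alpha-1}$, and
$r$ is of order $n^{-1/d}$ in (a) and $(ng)^{-1/d}$ in (b). The upper bounds use
the same orders up to logarithmic factors. In all cases $r=o(b)$. The exponent of
$n$ in $\sqrt n\,gr$ is
\begin{equation}\label{eq:exponents}
\frac12-\frac1d-\frac{\alpha-1}{2\alpha+d}\quad\text{in (a)},\qquad
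\frac12-\frac1d-\frac{d-1}d\cdot\frac{\alpha-1}{2\alpha+d}\quad\text{in (b)}.
\end{equation}
The first is negative exactly when $\alpha>d^2/4$. The second is negative exactly
when $\alpha>d^2/2-1$.

\paragraph{The upper bounds.}
Reserve $n_0=\lceil n/\log n\rceil$ units. With probability tending to one, they
contain at least $cn_0b^d$ disjoint interpolation groups in each cube of side
$b$. Averaging the interpolating polynomials gives a piecewise polynomial
$\hat\pi$. By \eqref{eq:interp} and Hoeffding's inequality, with probability
tending to one uniformly over $\Pi$, on every cube
\[
|\hat\pi-\pi|\le Cb^\alpha\log n,\qquad
\|\nabla(\hat\pi-\pi)\|\le Cg,\qquad g:=b^{\alpha-1}\log n.
\]
On this event, $\hat\eta=\logit\hat\pi$ has Lipschitz constant at most $C$ on
each cube, and $\hat\eta-\eta$ has Lipschitz constant at most $Cg$. If $\hat\eta$
is undefined, return no pairs.

Stratify the other units as follows. For (a), use dyadic cubes with side $r$ of
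order $(\log n/n)^{1/d}$. For (b), use dyadic cubes with side $r$ of order
$\{\log n/(ng)\}^{1/d}$, and split each by the value of
$\lfloor\hat\eta(X_i)/(gr)\rfloor$. In both cases there are $O(n/\log n)$
nonempty strata. Apply Step~5 to each stratum. By \eqref{eq:count} and the
Cauchy--Schwarz inequality, the expected number of pairs is at least
$n\,\E\min(\pi_i,1-\pi_i)-o(n)$.

This design is swap invariant. Given $X$, the pairs, and all other treatments,
the assignments in the pairs are therefore independent. Unit $i$ is treated
rather than its partner $j$ with log odds $\eta(X_i)-\eta(X_j)$. In (b), these
log odds are $O(gr)$.

In (a), we add a deletion step. Keep a pair with treated unit $i$ and control $j$
with probability $\min[1,\exp\{\hat\eta(X_j)-\hat\eta(X_i)\}]=1-O(r)$. Condition
also on which pairs are kept and on the treatments in the deleted pairs. The
assignments in the kept pairs remain independent, now with log odds
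$(\eta-\hat\eta)(X_i)-(\eta-\hat\eta)(X_j)=O(gr)$.

In both cases Pinsker's inequality gives $\Delta^+\le C\sqrt n\,gr+o(1)$. This
tends to zero above the stated threshold, by \eqref{eq:exponents}.

\paragraph{A prior for the lower bounds.}
Use cubes of side $b$, and a bump $\psi$ with a large core as in
Section~\ref{app:main}. Let $\varphi(x)$ have one block of length $d+1$ for each
cube. If $x$ lies in cube $k$ with local coordinates $y$, its $k$th block is
$a\psi(y)(1,y^\top)^\top$ and the other blocks are zero. Here $a=c_2b^\alpha$,
and we set $g=a/b$. Let
\[
\eta_\omega(x)=c_1x_1+\omega^\top\varphi(x),
\]
where the entries of $\omega$ are independent fair signs. For small $c_1,c_2>0$,
all the resulting propensity scores lie in $\Pi$.

Given $(X,Z)$, the blocks $\omega_k$ are independent. Call cube $k$ flat if the
log likelihood of its treatments varies by at most one over the values of
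$\omega_k$. In a flat cube, each value has posterior probability at least
$e^{-1}2^{-d-1}$.

Suppose the cube contains $n_k$ units. A Taylor expansion about the true
$\omega_k$ bounds the variation of the log likelihood by
$C\|\sum_i(Z_i-\pi_i)\varphi(X_i)\|+Ca^2n_k$, where the sum is over the cube. Its
mean given $X$ is at most $C(a\sqrt{n_k}+a^2n_k)$. We have $nb^d\to\infty$ and
$a^2nb^d\le Cc_2^2$. By Markov's inequality, the expected number of units in
cubes that are not flat is at most
\[
C\sum_k\E\big(an_k^{3/2}+a^2n_k^2\big)\le Cc_2n.
\]
Call a unit regular if it lies in the core of a flat cube. Choose $\psi$, and
then $c_2$, so that the expected number of other units is at most $\kappa n/4$.

\paragraph{The likelihood ratio of a swap.}
Let $p_\omega(z,M)$ be the joint probability of $(Z,M)$ given $X$, and put
$R_\omega=p_\omega(Z^*,M)/p_\omega(Z,M)$. The law of $(Z^*,M)$ is invariant under
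swaps. Comparing both numerator and denominator with that law gives
\begin{equation}\label{eq:R}
\E|R_\omega-1|\le4\sup_\Pi\Delta^+.
\end{equation}
For the $l$th pair, with treated unit $i$ and control $j$, put
$v_l=\varphi(X_j)-\varphi(X_i)$. Let $\sigma_l\in\{0,1\}$ indicate whether $Z^*$
swaps this pair, and let $V=\sum_l\sigma_lv_l$. The design does not depend on
$\omega$. Hence $R_\omega$ equals $\exp(\omega^\top V)$ times a factor that does
not involve $\omega$.

Obtain $\omega'$ from $\omega$ by independently redrawing the blocks of the flat
cubes from their posterior. Then $(\omega',X,Z,M,\sigma)$ has the same law as
$(\omega,X,Z,M,\sigma)$. With $W=(\omega-\omega')^\top V$,
\begin{equation}\label{eq:two}
|R_\omega-1|+|R_{\omega'}-1|\ge\tfrac12\min(1,|W|).
\end{equation}
To see this, note that if both ratios are within $1/2$ of one, then
$W=\log R_\omega-\log R_{\omega'}$ and $|\log R|\le2|R-1|$ for each of them.

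Let $\tilde v_l$ and $\tilde V$ denote the restrictions to the flat cubes, and
condition on $(X,Z,M)$. The flat blocks of $\omega-\omega'$ are independent,
symmetric, and bounded. Their covariance matrices are at least $c$ times the
identity. Thus $\E W^2\ge c\,\E\|\tilde V\|^2$ and
$\E W^4\le C\,\E\|\tilde V\|^4$. The $\sigma_l$ are independent fair coins, so
\[
\E\|\tilde V\|^2=\tfrac14\Big\|\sum_l\tilde v_l\Big\|^2
+\tfrac14\sum_l\|\tilde v_l\|^2,\qquad
\E\|\tilde V\|^4\le C(\E\|\tilde V\|^2)^2.
\]
By \eqref{eq:PZ}, we have $W^2\ge c\sum_l\|\tilde v_l\|^2$ with conditional
probability at least $c$.

Call a pair distant if both its units are regular and $\|X_i-X_j\|\ge r$. Such a
pair has $\|\tilde v_l\|\ge gr$. Indeed, the norm is $g\|X_i-X_j\|$ if the units
share a cube, and it is at least $a=gb$ otherwise. Suppose the expected number of
distant pairs is at least $\kappa n/4$. Then there are at least $\kappa n/8$ of
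them with probability at least $\kappa/4$. Equations \eqref{eq:R} and
\eqref{eq:two} give
\begin{equation}\label{eq:lower}
\sup_\Pi\Delta^+\ge c\min(1,\sqrt n\,gr).
\end{equation}

\paragraph{The lower bound in (a).}
Take $r=c_3n^{-1/d}$. The expected number of couples of units within distance $r$
is at most $Cc_3^dn\le\kappa n/4$ for small $c_3$. The expected number of distant
pairs is then at least $\kappa n/2$, so \eqref{eq:lower} holds. By
\eqref{eq:exponents}, its right side is bounded away from zero when
$\alpha\le d^2/4$.

\paragraph{The lower bound in (b).}
Take $r=c_3(ng)^{-1/d}$. The function $\omega^\top\varphi$ has Lipschitz constant
at most $C_2g$, for a constant $C_2>0$. Call two units tight if
\[
\|X_i-X_j\|<r\qquad\text{and}\qquad c_1|X_{i1}-X_{j1}|\le2C_2gr.
\]
The expected number of tight couples is at most
$Cn^2gr^d=Cc_3^dn\le\kappa n/4$ for small $c_3$.

If the expected number of distant pairs is at least $\kappa n/4$, then
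\eqref{eq:lower} holds. Otherwise, the expected number of matched pairs that are
within distance $r$ but not tight is at least $\kappa n/4$. Each such pair has
$|\eta_\omega(X_i)-\eta_\omega(X_j)|\ge C_2gr$. Swap invariance cancels the design
from $R_\omega$. Writing $i_l$ and $j_l$ for the treated unit and the control of
pair $l$, we obtain
\[
\log R_\omega=\sum_l\sigma_l\{\eta_\omega(X_{j_l})-\eta_\omega(X_{i_l})\}.
\]
Applying \eqref{eq:PZ} to the coins $\sigma_l$ shows that
$|\log R_\omega|\ge c\sqrt n\,gr$ with probability at least $c$. With
\eqref{eq:R}, this again gives \eqref{eq:lower}. By \eqref{eq:exponents}, the
right side is bounded away from zero when $\alpha\le d^2/2-1$. \QED

\end{document}
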